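# Middle ends of properly embedded minimal surfaces are asymptotic to planes or catenoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Meeks' Standard Middle End Conjecture. Every middle end of a properly embedded minimal surface in $\mathbb R^3$, of finite or infinite genus, is $C^0$-asymptotic to a plane or a half-catenoid, with finite integer multiplicity. This follows from a theorem on proper minimal immersions in any codimension that assumes nothing about topology or curvature. We also show that a top or bottom end has these asymptotics if and only if it has quadratic area growth.

## 1. Introduction

### 1.1. The conjecture and previous results

Let $\mathcal M$ be the class of connected, properly embedded minimal surfaces in $\mathbb R^3$, without boundary and with at least two ends. Each $M\in\mathcal M$ has a limit tangent plane at infinity [CHM], which we take to be horizontal. Its ends are linearly ordered by height [FM]. An end that is neither the top nor the bottom end is a *middle end*. A *representative* of an end is a closed connected subsurface with compact boundary that contains the end. We write $r=(x_1^2+x_2^2)^{1/2}$.

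Two unbounded sets are *$C^0$-asymptotic* if the distance from a point of either set to the other set tends to zero as the point tends to infinity.

The following conjecture is stated in the introduction of [CKMR], where it is described as one of the two outstanding conjectures of the early 1990s on the ends of such surfaces. It appears as Meeks' Standard Middle End Conjecture in [MP].

> **Conjecture.** Every middle end of $M\in\mathcal M$ is $C^0$-asymptotic to a plane or to an end of a catenoid. If the end has infinite genus, the limit has finite integer multiplicity greater than one.

The best previous results are these.

- Hoffman and Meeks [HM] proved the conjecture for middle ends of finite genus. Collin [C] proved that every annular end is planar or catenoidal, which was the other of the two conjectures.
- Frohman and Meeks [FM] showed that every middle end has a representative in a region $\{|x_3|\le c\log r,\ r\ge2\}$. See [CKMR, §2].
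- Collin, Kusner, Meeks and Rosenberg [CKMR] proved that such a representative has quadratic area growth and finitely many ends. They also proved that its blow-down is a plane with integer multiplicity.
- Neel [N] extended quadratic area growth to regions within sub-logarithmic factors of the exterior of a cone. Colding and Minicozzi [CM2] proved that sublinear height forces Euclidean volume growth in all dimensions, and showed that this is sharp for varifolds [CM4].
- Bi [B] classified the connected, properly embedded minimal surfaces without boundary that have density two at infinity. This does not apply to an individual end.

Area bounds and blow-downs do not detect heights of order $\log r$. For example, they allow an end made of several sheets, with different heights or different logarithmic growths, joined by infinitely many necks. To my knowledge the conjecture has remained open in infinite genus, even for an end contained in a slab.

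### 1.2. New results

Let $P$ be the horizontal plane through the origin, and let $N|P|$ be the varifold given by $P$ with multiplicity $N$.

**Theorem A.** *The conjecture is true. Let $E$ be a one-ended representative of a middle end of $M\in\mathcal M$. There are $a,b\in\mathbb R$ and an integer $N\ge1$ with the following properties.*

1. *We have $x_3=a\log r+b+o(1)$ uniformly on $E$ as $r\to\infty$. The surface $E$ is $C^0$-asymptotic to a horizontal plane if $a=0$, and to a vertical half-catenoid if $a\ne0$.*
2. *For every divergent sequence $p_j\in E$, the translates $E-p_j$ converge as varifolds to $N|P|$.*
3. *The end has infinite genus if and only if $N\ge2$.*
4. *If $M$ has two limit ends, then $a=0$.*

We do not decide whether a middle end with $N\ge2$ exists. The conjecture makes no assertion about this.

The main step needs neither embeddedness nor codimension one, and it needs the logarithmic bound on one side only. Write
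$$x=(z,y)\in\mathbb R^2\times\mathbb R^{n-2},\qquad r=|z|,\qquad P=\{y=0\}.$$

**Theorem B.** *Let $\Sigma$ be a connected, noncompact, properly immersed minimal surface in $\mathbb R^n$, $n\ge3$, with compact (possibly empty) boundary. Suppose that for some $C$ and some $q<2$,*
$$-C\log(2+r)\le y_\alpha\le C(1+r)^q\quad\text{on }\Sigma,\qquad \alpha=1,\dots,n-2. \tag{H}$$
*Then $\Sigma$ has quadratic area growth and finitely many ends. For each end, with one-ended representative $E$, there are $a,b\in\mathbb R^{n-2}$ and an integer $N\ge1$ such that:*

1. *$y=a\log r+b+o(1)$ uniformly on $E$ as $r\to\infty$;*
2. *$E-p_j\to N|P|$ as varifolds for every divergent sequence $p_j\in E$;*
3. *$E$ is $C^0$-asymptotic to the graph $\{y=a\log r+b,\ r\ge1\}$;*
4. *if $N=1$, then outside a compact set $E$ is a graph over the exterior of a disc in $P$.*

For $n=3$ and $q=1$, the area bound and the finiteness of the number of ends are in [CKMR, Lemma 2.1 and Remark 2.3]. The new content is (1)–(3). The logarithmic lower bound cannot be weakened to $-C(1+r)^\varepsilon$ for any $\varepsilon>0$, as the holomorphic curves $\zeta\mapsto(\zeta^m,\zeta)$ show.

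Theorem B also applies to top and bottom ends.

**Theorem C.** *For any end of $M\in\mathcal M$, the following are equivalent.*

1. *Some representative is $C^0$-asymptotic to a horizontal plane or a vertical half-catenoid.*
2. *Some representative has quadratic area growth.*
3. *Some representative satisfies $|x_3|\le C(1+r)^q$ for some $C$ and some $q<2$.*

Finally, we obtain a Bernstein theorem.

**Corollary D.** *If $\Sigma$ is as in Theorem B, has no boundary and has $k$ ends, then it lies in an affine subspace of dimension at most $k+1$. In particular, if it has one end, it is a plane.*

Colding and Minicozzi [CM3] proved a Bernstein theorem in any codimension for minimal *discs* with slow sublinear height growth. Corollary D has a different height hypothesis and allows arbitrary genus.

### 1.3. The method

We start from the central idea of Neel [N]. He reads the inequality $|\Delta\log r|\le|\nabla x_3|^2/r^2$ of [CKMR] as a bound for the drift of $\log r$ along Brownian motion in terms of the quadratic variation of the height. He then sums this drift over the scales $r=e^k$, and identifies area with occupation time.

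We apply this scale-by-scale accounting to the *distribution of the height* under the occupation measure, and not only to the total mass of that measure. The argument has three parts.

1. Averages of convex functions of the height are convex in $\log r$, up to summable drift errors. Hence the distribution of $v$ converges, first for $v=y_\alpha/\log r$ and then for $v=y_\alpha-a_\alpha\log r$.
2. The same convexity gives $\int\log r\,|\nabla v|^2<\infty$.
3. The weight $\log r$ exactly compensates for the logarithmic kernel in the mean value inequality. It follows that every limit value of $v$ carries a definite mass in the limit distribution.

There are therefore only finitely many limit values. On a single end they form an interval, so there is just one.

The classical model for this argument is the theory of subharmonic functions of logarithmic growth in the plane; compare Hayman [H]. The proofs below are analytic and use no probability theory.

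## 2. Summable drift and area

In Sections 2–5, $\Sigma$ is as in Theorem B. We may assume $1\le q<2$. Gradients and Laplacians are intrinsic. Integrals are taken with respect to area, counted with multiplicity. Positive constants $c,C$ may change from line to line.

By (H), $r$ is a proper function on $\Sigma$. Where $r>0$, set
$$s=\log r,\qquad |\nabla y|^2=\sum_\alpha|\nabla y_\alpha|^2,\qquad \omega=r^{-2}|\nabla y|^2 .$$

Let $\xi^\perp$ denote the component of a vector $\xi$ normal to $\Sigma$. Tangential projection has trace $2$, so every orthonormal basis $\xi_1,\xi_2$ of $P$ satisfies
$$|\xi_1^\perp|^2+|\xi_2^\perp|^2=|\nabla y|^2. \tag{2.1}$$
Let $e_r,e_\theta$ be the polar frame of $P$. The Euclidean Hessian of $s$ is $r^{-2}(e_\theta\otimes e_\theta-e_r\otimes e_r)$. By minimality,
$$\Delta s=r^{-2}\big(|e_r^\perp|^2-|e_\theta^\perp|^2\big).$$
Also $|\nabla s|^2=r^{-2}(1-|e_r^\perp|^2)$. Therefore
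$$|\Delta s|\le\omega\le2r^{-2},\qquad |\nabla s|^2\le r^{-2}\le|\nabla s|^2+\omega. \tag{2.2}$$

Let $s_0\ge1$ be a large regular value of $s$, so that $\{r<e^{s_0}\}$ is nonempty and contains $\partial\Sigma$. Put $\Sigma_0=\{s\ge s_0\}$. The next proof adapts the use of a proper superharmonic function in [CKMR].

**Lemma 1.** *There is $\delta\in(0,1)$ such that $\int_{\Sigma_0}e^{\delta s}\omega<\infty$.*

*Proof.* By (H), we can choose $K>0$ such that the functions $u_\alpha=y_\alpha+Ks$ satisfy
$$s\le u_\alpha\le Ce^{qs}\quad\text{on }\Sigma_0 .$$
Choose $\gamma\in(0,1)$ so that $\delta:=2-q(2-\gamma)>0$. Then $\delta<1$ and $u_\alpha^{\gamma-2}\ge ce^{(\delta-2)s}$. Define
$$w=\sum_\alpha u_\alpha^\gamma-e^{-s}.$$
Since $\Delta u_\alpha=K\Delta s$,
$$\Delta w=-\gamma(1-\gamma)\sum_\alpha u_\alpha^{\gamma-2}|\nabla u_\alpha|^2-e^{-s}|\nabla s|^2+\Big(\gamma K\sum_\alpha u_\alpha^{\gamma-1}+e^{-s}\Big)\Delta s .$$
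The coefficient of $\Delta s$ is bounded. Moreover $e^{-s}\ge e^{(\delta-2)s}$ and
$$|\nabla y|^2\le C\Big(\sum_\alpha|\nabla u_\alpha|^2+|\nabla s|^2\Big).$$
Hence $\Delta w\le-ce^{\delta s}\omega+C\omega$. After increasing $s_0$ and decreasing $c$, we have
$$\Delta w\le-ce^{\delta s}\omega\quad\text{on }\Sigma_0. \tag{2.3}$$

The function $w$ tends to $+\infty$ at infinity. For a regular value $T>\max_{\partial\Sigma_0}w$, the divergence theorem gives
$$\int_{\Sigma_0\cap\{w\le T\}}\Delta w=\int_{\{w=T\}}|\nabla w|+\int_{\partial\Sigma_0}\partial_\nu w\ge-C.$$
Combine this with (2.3) and let $T\to\infty$. ∎

Fix $\eta\in C_c^\infty((-2,2))$ with $0\le\eta\le1$ and $\eta=1$ on $[-1,1]$. For a smooth function $f$ on $\Sigma_0$ and $\tau\ge\tau_0:=s_0+2$, define
$$A_\tau=\{|s-\tau|\le1\},\qquad m_f(\tau)=\int f\,\eta(s-\tau)\,|\nabla s|^2,\qquad D_f(\tau)=\int f\,\eta(s-\tau)\,\Delta s .$$
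Thus $m_f(\tau)$ is an unnormalized average of $f$ at radius $e^\tau$, and $D_f(\tau)$ is the error caused by the drift. Lemma 1 gives
$$\int_{\{|s-\tau|\le2\}}\omega\le Ce^{-\delta\tau}. \tag{2.4}$$

Integrating the divergence of the compactly supported field $f\,\eta(s-\tau)\nabla s$ gives
$$m_f'-D_f=\int\eta(s-\tau)\,\langle\nabla f,\nabla s\rangle. \tag{2.5}$$
Differentiating in $\tau$ and integrating by parts gives
$$(m_f'-D_f)'=\int\eta(s-\tau)\,\Delta f. \tag{2.6}$$

Taking $f=1$ in (2.5), we get $|m_1'|\le Ce^{-\delta\tau}$. So $m_1(\tau)$ has a finite limit. By (2.2) and (2.4),
$$\operatorname{Area}(A_\tau)\le Ce^{2\tau}. \tag{2.7}$$
Hence $\Sigma$ has quadratic area growth.

For a regular value $t\ge s_0$, the surface $\{s\ge t\}$ has finitely many components, because each one meets the compact curve $\{s=t\}$. For large $\tau$, each noncompact component contains a point with $s=\tau$. By the monotonicity formula in the ball of radius $e^\tau/2$ about that point, the component contributes at least $\pi e^{2\tau}/4$ to $\operatorname{Area}(A_\tau)$. So the number of noncompact components is bounded independently of $t$, and $\Sigma$ has finitely many ends.

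Increase $s_0$ so that every noncompact component of $\Sigma_0$ has one end. **In Sections 3–5 we work on one such component $E$.** All sets and integrals are now taken in $E$, and (2.4)–(2.7) continue to hold. Any other one-ended representative of the same end agrees with $E$ outside a compact set.

## 3. Mean values and convexity

Let $B_t(p)$ be the part of $E$ that is mapped into the Euclidean ball of radius $t$ about the image of $p$. Write $g_-=\max(-g,0)$.

**Lemma 2.** *There is a constant $C_0$ such that, for every smooth $f\ge0$ on $E$ and every $p\in E$ with $\tau=s(p)\ge\tau_0$,*
$$f(p)\le C_0\Big(m_f(\tau)+\int_{A_\tau}f\omega+\tau\int_{A_\tau}(\Delta f)_-+e^{-2\tau}\sup_{A_\tau}(\Delta f)_-\Big).$$

*Proof.* Put $\rho=e^\tau/2>1$ and $d=|x-p|$. On $B_\rho(p)$ we have $\rho\le r\le3\rho$. Thus $B_\rho(p)$ lies in $A_\tau$ and misses $\partial E$.

For $0<t_1<t_2\le\rho$, the mean value formula for minimal surfaces [CM1, Chapter 1] states that
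$$\Big[t^{-2}\int_{B_t(p)}f\Big]_{t=t_1}^{t=t_2}=\int_{B_{t_2}(p)\setminus B_{t_1}(p)}f\,\frac{|(x-p)^\perp|^2}{d^4}+\frac12\int_{t_1}^{t_2}t^{-3}\int_{B_t(p)}(t^2-d^2)\,\Delta f\;dt. \tag{3.1}$$
Taking $f=1$ and using (2.7), we obtain
$$\operatorname{Area}(B_t(p))\le Ct^2\qquad(0<t\le\rho). \tag{3.2}$$
For general $f\ge0$, take $t_2=\rho$ and let $t_1\to0$. This gives
$$\pi f(p)\le\rho^{-2}\int_{B_\rho(p)}f+\frac12\int_0^\rho\frac1t\int_{B_t(p)}(\Delta f)_-\;dt .$$

On $B_\rho(p)$ we have $\rho^{-2}\le9r^{-2}\le9(|\nabla s|^2+\omega)$. So the first term on the right is at most $9m_f(\tau)+9\int_{A_\tau}f\omega$.

In the second term, the range $1/\rho\le t\le\rho$ contributes at most $\tau\int_{A_\tau}(\Delta f)_-$. By (3.2), the range $t\le1/\rho$ contributes at most $C\rho^{-2}\sup_{A_\tau}(\Delta f)_-$. ∎

The next lemma is not needed for middle ends, where its conclusion is already known.

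**Lemma 3.** *We have $|y|\le Cs$ on $E$.*

*Proof.* It suffices to show that $u=y_\alpha+Ks\ge0$ is at most $Cs$. Since $|\Delta u|\le K\omega$, (2.4) and (2.6) show that $m_u'-D_u$ is bounded.

Suppose that $u\le Ce^{\beta s}$ for some $\beta>0$. By (2.4),
$$|D_u(\tau)|+\int_{A_\tau}u\omega\le Ce^{(\beta-\delta)\tau}.$$
Integrating $m_u'$ and applying Lemma 2, we get
$$u\le Cs\big(1+e^{(\beta-\delta)s}\big).$$
If $\beta\le\delta$, this is the claim. Otherwise it implies $u\le Ce^{(\beta-\delta/2)s}$. Starting from $\beta=q$, we reach $\beta\le\delta$ in finitely many steps. ∎

**Lemma 4.** *Let $f$ be smooth on $E$, with $0\le f\le Cs$ and $\Delta f\ge-L\omega$ for a constant $L\ge0$.*

(a) *The quotient $m_f(\tau)/\tau$ has a finite limit, and $\int|\Delta f|<\infty$.*

(b) *If also $f=o(s)$ at infinity, then $m_f(\tau)$ has a finite limit, $f$ is bounded, and $\int s|\Delta f|<\infty$.*

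*Proof.* Put $h=\Delta f+L\omega\ge0$ and $\Omega(\tau)=\int\eta(s-\tau)\,\omega$. By (2.4), $\Omega=O(e^{-\delta\tau})$ and $D_f=O(\tau e^{-\delta\tau})$. We may therefore define
$$F(\tau)=m_f(\tau)+\int_\tau^\infty D_f(t)\,dt+L\int_\tau^\infty(t-\tau)\,\Omega(t)\,dt,$$
and $F-m_f\to0$ as $\tau\to\infty$. By (2.6),
$$F''(\tau)=\int\eta(s-\tau)\,h\ge0. \tag{3.3}$$

(a) Since $m_1$ is bounded, $F=O(\tau)$. By convexity, $F'$ increases to a finite limit $\lambda$. Hence $m_f(\tau)/\tau\to\lambda$ and $\int_{\tau_0}^\infty F''<\infty$. Tonelli's theorem applied to (3.3) gives $\int h<\infty$. Lemma 1 then gives $\int|\Delta f|<\infty$.

(b) Now $\lambda=0$, so $F'\le0$. Since $m_f\ge0$, the function $F$ is bounded below. Thus $F$ and $m_f$ converge, and
$$\int_{\tau_0}^\infty(\tau-\tau_0)F''(\tau)\,d\tau=-\int_{\tau_0}^\infty F'(\tau)\,d\tau<\infty .$$
Tonelli's theorem gives $\int sh<\infty$, and so $\int s|\Delta f|<\infty$ by Lemma 1. Finally, $(\Delta f)_-\le L\omega$, so all four terms on the right in Lemma 2 are bounded. Hence $f$ is bounded. ∎

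## 4. Convergence of the height

The following proposition turns convergence in distribution into uniform convergence.

**Proposition 5.** *Let $v$ be a bounded smooth function on $E$, and put $g=|\nabla v|^2+|\Delta v|$. Assume that:*

(i) *$g$ is bounded, and $\tau\int_{A_\tau}g\to0$ as $\tau\to\infty$;*

(ii) *$m_{\psi(v)}(\tau)$ converges for every smooth convex function $\psi:\mathbb R\to[0,\infty)$.*

*Then $v$ has a limit at infinity on $E$.*

*Proof.* Let $\Lambda$ be the set of limits of $v$ along divergent sequences in $E$.

*The set $\Lambda$ is an interval.* For a regular value $t>s_0$, let $E_t$ be the unique noncompact component of $E\cap\{s\ge t\}$. These sets are connected and nested, and each has relatively compact complement in $E$. Hence $\Lambda=\bigcap_t\overline{v(E_t)}$ is a nonempty compact interval.

*The set $\Lambda$ is finite.* Let $\chi\in C_c^\infty(\mathbb R)$. For large $L$, both $\chi(t)+L(1+t^2)$ and $L(1+t^2)$ are convex and nonnegative. By (ii), the limit
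$$\mu(\chi)=\lim_{\tau\to\infty}m_{\chi(v)}(\tau)$$
exists.

Suppose that $0\le\chi\le1$ and that $\chi(t_*)=1$ for some $t_*\in\Lambda$. Choose a divergent sequence $p_j$ with $v(p_j)\to t_*$, and apply Lemma 2 to $f=\chi(v)$ at $p_j$. We have $|\Delta f|\le C_\chi g$, so the last three terms in that lemma tend to zero by (2.4) and (i). Therefore
$$1\le C_0\,\mu(\chi).$$
The constant $C_0$ does not depend on $\chi$.

Given $k$ distinct points of $\Lambda$, choose such functions $\chi_1,\dots,\chi_k$ with disjoint supports. Then $\sum_i\chi_i\le1$, so
$$k\le C_0\sum_i\mu(\chi_i)\le C_0\lim_{\tau\to\infty}m_1(\tau).$$
Thus $\Lambda$ is finite. Being an interval, it is a single point. ∎

**Proof of Theorem B(1).** Fix $\alpha$. We apply Proposition 5 twice.

*Step 1: the logarithmic term.* Let $v=y_\alpha/s$, which is bounded by Lemma 3. Since $sv$ is harmonic,
$$s\Delta v=-2\langle\nabla s,\nabla v\rangle-v\Delta s. \tag{4.1}$$
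Let $\psi\ge0$ be smooth and convex, and put $f=s\psi(v)$. Then $0\le f\le Cs$, and (4.1) gives
$$\Delta f=s\,\psi''(v)|\nabla v|^2+\big(\psi(v)-v\psi'(v)\big)\Delta s\ge-C\omega. \tag{4.2}$$
By Lemma 4(a), $m_f(\tau)/\tau$ converges. Since $|s-\tau|\le2$ on the support of $\eta(s-\tau)$,
$$m_f(\tau)/\tau=m_{\psi(v)}(\tau)+O(1/\tau).$$
This proves (ii).

Next take $\psi(t)=t^2$. Lemma 4(a), Lemma 1 and (4.2) give $\int s|\nabla v|^2<\infty$. In particular $\tau\int_{A_\tau}|\nabla v|^2\to0$. By (4.1) and the Cauchy–Schwarz inequality,
$$\tau\int_{A_\tau}|\Delta v|\le C\,m_1(\tau)^{1/2}\Big(\int_{A_\tau}|\nabla v|^2\Big)^{1/2}+C\int_{A_\tau}\omega\longrightarrow0 .$$
Also $\nabla v=(\nabla y_\alpha-v\nabla s)/s$ is bounded, and then $\Delta v$ is bounded by (4.1). This proves (i).

By Proposition 5, $y_\alpha/s$ has a limit $a_\alpha$.

*Step 2: the constant term.* Now let $v=y_\alpha-a_\alpha s$. Then $v=o(s)$, the gradient $\nabla v$ is bounded, and $\Delta v=-a_\alpha\Delta s$. For smooth $\psi$,
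$$\Delta\psi(v)=\psi''(v)|\nabla v|^2-a_\alpha\psi'(v)\Delta s. \tag{4.3}$$

First take $\psi(t)=\sqrt{1+t^2}$. Then $\Delta\psi(v)\ge-|a_\alpha|\,\omega$ and $\psi(v)=o(s)$. By Lemma 4(b), $v$ is bounded.

It follows from (4.3) that Lemma 4(b) applies to $\psi(v)$ for every smooth convex $\psi\ge0$. This proves (ii). Taking $\psi(t)=t^2$ and using Lemma 1, we also obtain
$$\int_E s\,|\nabla(y_\alpha-a_\alpha s)|^2<\infty. \tag{4.4}$$
Together with (2.2) and (2.4), this proves (i).

By Proposition 5, $y_\alpha-a_\alpha s$ has a limit $b_\alpha$. ∎

## 5. Multiplicity

We now prove parts (2)–(4) of Theorem B. We use three standard results from [S].

- *Compactness.* Stationary integral varifolds with locally uniform mass bounds have a subsequence converging to a stationary integral varifold.
- *Constancy.* A stationary integral 2-varifold in an open set $U$, supported in a connected set $P\cap U$, is an integer multiple of $|P|$ in $U$.
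- *Allard's theorem.* If smooth minimal surfaces converge as varifolds to a plane with multiplicity one, then they converge locally smoothly as single graphs.

**The integer $N$.** The blow-down argument is as in [CKMR]. By (2.7) and Lemma 3, every sequence $R_j\to\infty$ has a subsequence along which $R_j^{-1}E\to N|P|$ in $\mathbb R^n\setminus\{0\}$, for some integer $N$. The definition of $m_1$ is scale invariant, so passing to the limit gives
$$\lim_{\tau\to\infty}m_1(\tau)=2\pi N\int_{\mathbb R}\eta .$$
Thus $N$ does not depend on the subsequence. Lemma 2 with $f=1$ shows that $N\ge1$. We have proved that
$$R^{-1}E\to N|P|\quad\text{in }\mathbb R^n\setminus\{0\}\text{ as }R\to\infty. \tag{5.1}$$

**Proof of B(4).** Suppose $N=1$. By (5.1) and Allard's theorem, $E\cap\{R\le r\le2R\}$ is a single graph over the corresponding annulus for all large $R$. ∎

**Proof of B(2).** We show that no multiplicity is lost between scale $r(p_j)$ and scale $1$. Put $V=y-as-b$, and write
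$$p=p_j,\qquad\tau=s(p),\qquad\rho=e^\tau/2,\qquad d=|x-p|,\qquad\varepsilon_j=\sup_{A_\tau}|V|.$$
By B(1), $\varepsilon_j\to0$. On $B_\rho(p)$,
$$|y-y(p)|\le2\varepsilon_j+Cd/\rho,\qquad|\nabla y|\le|\nabla V|+C/\rho. \tag{5.2}$$
By (3.2), (5.2), compactness and constancy, every subsequence of $E-p_j$ has a further subsequence converging to $N'|P|$ for some integer $N'$. Along it, $\operatorname{Area}(B_1(p))\to\pi N'$. By (5.1), $\rho^{-2}\operatorname{Area}(B_\rho(p))\to\pi N$.

From (2.1) and (5.2),
$$|(x-p)^\perp|\le d\,|\nabla y|+|y-y(p)|\le d\,|\nabla V|+Cd/\rho+2\varepsilon_j .$$
Apply (3.1) with $f=1$, and use (3.2) on dyadic shells:
$$\begin{aligned}
0\le\frac{\operatorname{Area}(B_\rho(p))}{\rho^2}-\operatorname{Area}(B_1(p))
&\le C\int_{B_\rho(p)\setminus B_1(p)}\Big(\frac{|\nabla V|^2}{d^2}+\frac1{\rho^2d^2}+\frac{\varepsilon_j^2}{d^4}\Big)\\
&\le C\int_{A_\tau}|\nabla V|^2+C\,\frac{\log(2\rho)}{\rho^2}+C\varepsilon_j^2 .
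\end{aligned}$$
The right side tends to zero by (4.4). Hence $N'=N$. ∎

**Proof of B(3).** By B(1), far points of $E$ are close to the graph. For the converse, it suffices by B(1) to show that $\operatorname{dist}(\zeta,z(E))\to0$ as $\zeta\to\infty$ in $\mathbb R^2$.

Suppose instead that $\operatorname{dist}(\zeta_j,z(E))>\varepsilon>0$ with $|\zeta_j|\to\infty$. The set $z(E)$ is closed, because $r$ is proper. It is connected and unbounded, so it meets the circle $\{|z|=|\zeta_j|\}$ for large $j$. Hence there is a point $c_j$ on this circle whose distance to $z(E)$ is exactly $\varepsilon$.

Choose $p_j\in E$ with $|z(p_j)-c_j|=\varepsilon$. Then $p_j$ diverges, and $E-p_j$ misses the open ball of radius $\varepsilon$ centred at $(c_j-z(p_j),0)$. These centres lie in a bounded subset of $P$, which contradicts B(2). ∎

This completes the proof of Theorem B.

## 6. Applications

**Proof of Theorem A.** By [FM] (see [CKMR, §2]), the middle end has a representative in $\{|x_3|\le c\log r,\ r\ge2\}$. Theorem B applies to it.

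If $a\ne0$, the graph $x_3=a\log r+b$ differs by $O(r^{-2})$ from the half-catenoid
$$x_3=a\operatorname{arcosh}(r/|a|)+b-a\log(2/|a|).$$
This proves (1) and (2).

If $N=1$, the end is annular by B(4), so it has finite genus. Conversely, a one-ended representative of finite genus is an annulus outside a compact set. Collin's theorem [C] says that an annular end of $M\in\mathcal M$ has finite total curvature. Being embedded, it is a single planar or catenoidal graph outside a compact set, so $N=1$. This proves (3).

Finally, suppose that $M$ has two limit ends. By [CKMR, Theorem 1.1] they are the top and bottom ends, so every middle end has middle ends above and below it. By [CKMR, Theorem 3.3 and its proof], any two middle ends are separated by a horizontal plane that meets $M$ in a compact set. Hence $x_3$ is bounded on $E$, and $a=0$. ∎

**Proof of Theorem C.** By the construction of the limit tangent plane [CHM], $\mathbb R^3\setminus M$ contains a graph over the exterior of a disc that is asymptotic to a horizontal plane or a vertical half-catenoid. Extend it continuously to a graph over all of $P$. The extended graph meets $M$ in a compact set, so each end of $M$ has a representative on one side of it. After a reflection, we may assume that all sufficiently small representatives $E$ of the given end satisfy
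$$x_3\ge-C\log(2+r). \tag{6.1}$$

Now (3) implies (1) and (2) by Theorem B, and (1) clearly implies (3). It remains to show that (2) implies (3).

Assume that $E$ has quadratic area growth. Choose $R_0>0$ with $\partial E\subset\{|x|<R_0\}$. The identities $\operatorname{div}_Ex=2$ and $\operatorname{div}_E(x/|x|^2)=2|x^\perp|^2/|x|^4$ give
$$\int_{E\cap\{R_0\le|x|\le R\}}\frac{|x^\perp|^2}{|x|^4}=R^{-2}\operatorname{Area}(E\cap\{|x|\le R\})+O(1)=O(1).$$
The tails of this integral tend to zero. By the Cauchy–Schwarz inequality,
$$\int_{E\cap\{R/4\le|x|\le2R\}}\frac{|x^\perp|}{|x|}=o(R^2). \tag{6.2}$$

Choose a smooth nonincreasing function $\varphi$ with $\varphi=1$ on $[0,1/4]$, $\varphi=0$ on $[2,\infty)$, and $\varphi'<0$ on $[1/2,3/2]$. Since $x_3$ is harmonic, for large $R$ the integral
$$\int_E\big\langle\nabla x_3,\nabla\big(\varphi(|x|/R)\big)\big\rangle$$
equals the flux of $x_3$ through $\partial E$, which does not depend on $R$. Thus
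$$\int_E\big|\varphi'(|x|/R)\big|\,\frac{x_3-\langle e_3,x^\perp\rangle}{|x|}=O(R).$$
By (6.1), the negative part of $x_3$ contributes $O(R\log R)$ to this integral. With (6.2), we conclude that
$$\int_{E\cap\{R/2\le|x|\le3R/2\}}|x_3|=o(R^3).$$

Let $p\in E$ with $|p|=R$. Apply the mean value inequality on $B_{R/2}(p)$ to the nonnegative harmonic function $x_3+C\log(2+2R)$. Together with (6.1), it gives $|x_3(p)|=o(R)$, uniformly in $p$. So (3) holds with $q=1$. ∎

**Proof of Corollary D.** Let $a^{(1)},\dots,a^{(k)}\in\mathbb R^{n-2}$ be the logarithmic coefficients of the ends. The linear forms $\ell$ on $\mathbb R^{n-2}$ with $\ell(a^{(1)})=\dots=\ell(a^{(k)})$ form a space of dimension at least $n-1-k$. It suffices to show that the harmonic function $\ell(y)$ is constant on $\Sigma$ for each such $\ell$.

If the common value were nonzero, then $\ell(y)$ would tend to $+\infty$ on every end, or to $-\infty$ on every end. This contradicts the maximum principle. So the common value is zero, and $\ell(y)$ is bounded by B(1).

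Let $w$ be the function in the proof of Lemma 1. For $\varepsilon>0$, the function $\ell(y)-\varepsilon w$ is subharmonic on $\Sigma_0$ and tends to $-\infty$. It therefore attains its maximum on $\partial\Sigma_0$. Letting $\varepsilon\to0$, we see that $\ell(y)$ attains its supremum over $\Sigma$ in the compact set $\{r\le e^{s_0}\}$. By the strong maximum principle it is constant. ∎
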